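\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\tH}{\mathrm{H}}
\newcommand{\tC}{\mathrm{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\widetilde{\mathrm{Sh}}}
\DeclareMathOperator{\Ind}{Ind}
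\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}

\title{A Free Resolution of the Symplectic Steinberg Module\\ and the Top Cohomology of All Congruence Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pal constructed a resolution of the symplectic Steinberg module that is rationally projective over $\Sp_{2n}(R)$ when $R$ is a PID with finitely many units. She used it to find the top cohomology of the level $p$ congruence subgroup when $R$ is Euclidean and its units surject onto those of $R/(p)$. We give a variant of her resolution that is integrally free over every field. Our main result determines the top rational cohomology of every congruence subgroup of $\Sp_{2n}$ or $\SL_{n+1}$ over every number ring. If the ring has infinitely many units, it is the top homology of the quotient of the Tits building, and this holds for all simply connected Chevalley groups. For the remaining rings, all additional classes are induced from the interior cohomology of $\SL_2$, $\SL_3$ and $\Sp_4$, and we give an exact formula.
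\end{abstract}

\tableofcontents

\section{Introduction}

Let $R$ be the ring of integers of a number field $K$, and let $G$ be a simply connected Chevalley group of rank $n\ge1$, for example $\Sp_{2n}$ or $\SL_{n+1}$. A \emph{congruence subgroup} is the intersection of $G(K)$ with a compact open subgroup of the finite adelic group $G(\A_f)$. The basic examples are the principal congruence subgroups $\Gamma(\mf b)=\ker(G(R)\to G(R/\mf b))$, for nonzero ideals $\mf b\subset R$. This paper computes the rational cohomology of congruence subgroups in the highest degree in which it can be nonzero.

\paragraph{Borel--Serre duality and Steinberg modules.}
Let $X$ be the symmetric space of $G(K\otimes\R)$ and put $\nu=\dim X-n$. Let $\TT$ be the Tits building of $G(K)$ and $\St=\widetilde\tH_{n-1}(\TT)$ the Steinberg module. By Borel--Serre \cite{BS}, a congruence subgroup $\Gamma$ has virtual cohomological dimension $\nu$, and $\tH^\nu(\Gamma;\Q)\cong(\St\otimes\Q)_\Gamma$. The projection $\TT\to\Gamma\backslash\TT$ therefore induces a map
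\begin{equation}\label{eq:LS}
\tH^\nu(\Gamma;\Q)\longrightarrow\widetilde\tH_{n-1}(\Gamma\backslash\TT;\Q),
\end{equation}
whose target is the homology of a finite complex. We write $\St(W)$ and $\St^\omega(V)$ for the Steinberg modules of $\SL(W)$ and $\Sp(V)$.

\paragraph{The symplectic Sharbly resolution.}
Our starting point is the following pair of results.

\begin{theorem}[Pal, {\cite[Theorems 1.3 and 1.5]{Pal}}]\label{thm:pal}
Let $\mc O$ be a PID with fraction field $F$.
\begin{enumerate}
\item The module $\St^\omega(F^{2n})$ has an explicit resolution built from Lee--Szczarba's Sharbly complexes. If $\mc O^\times$ is finite, its rationalization is projective over $\Q[\Sp_{2n}(\mc O)]$.
\item Suppose $\mc O$ is Euclidean, $p$ is a prime with residue field $\F$, and $\mc O^\times\to\F^\times$ is onto. Then the coinvariants of $\St^\omega(F^{2n})$ under the level $p$ subgroup are $\St^\omega(\F^{2n})$.
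\end{enumerate}
\end{theorem}

A modification of the construction removes both the hypothesis on units and the need to rationalize. Let $\Sh_k(W)$ be the free abelian group on sequences of $\dim W+k$ nonzero vectors that span $W$.

\begin{theorem}\label{thm:free}
Let $V$ be a symplectic space of dimension $2n$ over any field. Then $\St^\omega(V)$ has a resolution by free $\Z[\Sp(V)]$-modules with degree $d$ term
\[
\bigoplus\Sh_{k_1}(W_1)\otimes\dots\otimes\Sh_{k_m}(W_m).
\]
The sum is over ordered orthogonal decompositions $V=W_1\oplus\dots\oplus W_m$ into nonzero symplectic subspaces and integers $k_i\geq 0$ with $k_1+\dots+k_m+n-m=d$. The differential is \eqref{eq:diff}.
\end{theorem}

This resolution is free over every subgroup of $\Sp(V)$. Most of our work goes into the second part of Theorem \ref{thm:pal}, where we drop all assumptions on the number ring and on the level.

\paragraph{Rings with infinitely many units.}
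Lee--Szczarba \cite{LS} conjectured that \eqref{eq:LS} is an isomorphism for the prime level subgroups of $\SL_{n+1}(\Z)$. Ash \cite{Ash} disproved this for $\SL_3$, and Miller--Patzt--Putman \cite{MPP} showed that it holds exactly when $p\le5$. Pal \cite{PalSL} proved it for certain small primes in Euclidean number rings. For general levels and rings, the results we know of in arbitrary rank are lower bounds \cite{CFP,BH,Sch,CS,MPalP}. We show that the conjectured statement can fail rationally only over $\Z$ and imaginary quadratic rings.

\begin{theorem}\label{thm:A}
If $R^\times$ is infinite, then \eqref{eq:LS} is an isomorphism for every simply connected Chevalley group $G$ and every congruence subgroup $\Gamma\subset G(K)$.
\end{theorem}

Let $S$ be the set of simple roots. For $I\subset S$, let $P_I$ be the standard parabolic subgroup whose Levi factor has simple roots $I$, so that $B=P_\emptyset$ is the Borel subgroup. Let $h$ be the class number of $R$. For a nonzero ideal $\mf b$ put
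\[
t=h\cdot\bigl|\operatorname{coker}(R^\times\to(R/\mf b)^\times)\bigr|,\qquad
o_I=t^{\,n-|I|}\,[G(R/\mf b):P_I(R/\mf b)].
\]

\begin{corollary}\label{cor:A}
If $R^\times$ is infinite, then $\dim\tH^\nu(\Gamma(\mf b);\Q)=\sum_{I\subset S}(-1)^{|I|}o_I$. In particular:
\begin{enumerate}
\item $\dim\tH^\nu(G(R);\Q)=(h-1)^n$.
\item If $\mf b$ is prime with residue field $\F$, then $\tH^\nu(\Gamma(\mf b);\Q)$ is the rational Steinberg module of $G(\F)$ if and only if $h=1$ and $R^\times\to\F^\times$ is onto.
\end{enumerate}
\end{corollary}

For these rings, part (1) shows that the lower bounds of Church--Farb--Putman \cite{CFP} for $\SL_{n+1}$ and Br\"uck--Himes \cite{BH} for $\Sp_{2n}$ are equalities. For earlier work on the vanishing case $h=1$, see \cite{LS,CFP,BSS,Gen}.

\paragraph{Rings with finitely many units.}
Here it is convenient to treat all levels together. Call a module \emph{smooth} if each vector is fixed by a congruence subgroup, and let $\Ind$ denote smooth induction. Put
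\[
\mc V(G)=\varinjlim_\Gamma\Hom_\Gamma(\St,\CC),\qquad
\mc E(G)=\Ind_B^G\CC\Big/\sum_{\alpha\in S}\Ind_{P_{\{\alpha\}}}^G\CC,\qquad
\mc H^q_!(G)=\varinjlim_\Gamma\tH^q_!(\Gamma),
\]
where $\tH^q_!(\Gamma)$ is the \emph{interior cohomology}, the image of $\tH^q_c(\Gamma\backslash X;\CC)$ in $\tH^q(\Gamma;\CC)$. The complex dual of \eqref{eq:LS} is the natural map $\mc E(G)^\Gamma\to\mc V(G)^\Gamma$.

For $J\subset S$, let $M_J$ be the derived group of the Levi factor of $P_J$. Let $J^\perp$ be the set of simple roots orthogonal to $J$, and put $J^+=J\sqcup J^\perp$. Components and adjacency always refer to the Dynkin diagram.

\begin{theorem}\label{thm:B}
Let $K$ be $\Q$ or imaginary quadratic. Then $\mc V(G)$ has a finite $G(K)$-invariant filtration with associated graded module
\[
\bigoplus_{J\subset S}\Ind_{P_{J^+}}^G\Bigl(\mc E(M_{J^\perp})\otimes\bigotimes_{C}\mc H_!^{|C|}(M_C)\Bigr),
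\]
where $C$ runs over the components of $J$, and $P_{J^+}(K)$ acts by conjugation through its Levi quotient. If $G$ is $\Sp_{2n}$ or $\SL_{n+1}$, the summand for $J$ vanishes unless
\begin{itemize}
\item every $M_C$ is $\SL_2$, $\SL_3$ or $\Sp_4$, when $K=\Q$;
\item every $M_C$ is $\SL_2$, when $K$ is imaginary quadratic.
\end{itemize}
\end{theorem}

Taking $\Gamma$-invariants is exact on smooth modules, so this describes $\tH^\nu(\Gamma;\CC)$ for every $\Gamma$. For instance, at a fixed level three numbers determine the answer in all ranks.

\begin{corollary}\label{cor:B}
Let $R=\Z$, let $G$ be $\Sp_{2n}$ or $\SL_{n+1}$, and let $\mf b=(N)$ with $N\ge3$. For $C$ of type $A_1$, $A_2$ or $C_2$, let $c_C$ be the dimension of $\tH^{|C|}_!$ of the level $N$ subgroup of $M_C(\Z)$. Put $c_C=0$ for all other $C$, and let $c_J$ be the product of the $c_C$ over the components of $J$. Then
\[
\dim\tH^\nu(\Gamma(N);\Q)=\sum_{J\subset S}c_J\sum_{I\subset J^\perp}(-1)^{|I|}o_{I\cup J}.
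\]
\end{corollary}

The number $c_{A_1}$ is twice the genus of the modular curve of level $N$. We do not evaluate $c_{A_2}$ or $c_{C_2}$. Our cohomological results are in characteristic zero, so they do not recover the statement about torsion contained in Theorem \ref{thm:pal}(2). In rank one, Theorem \ref{thm:A} follows from Serre \cite{Ser}. For the rank two groups $\SL_3$ and $\Sp_4$ over $\Q$, see the boundary computations in \cite{LSch,OS}.

\paragraph{Proof outline.}
Theorem \ref{thm:free} is deduced in Section \ref{sec:free} from an exact sequence of Pal. The rest of the paper is independent of it.

In Section \ref{sec:forms} we compute $\mc V(G)$ using cochains on the building with values in differential forms on $X$. The cohomology of a congruence subgroup is known below the real rank. The obstruction to using this is that a Levi subgroup can have a small simple factor, whose unknown cohomology lies in the degrees we need. We overcome it by sorting forms according to the subdiagram $J$ on which they fail to be invariant. A Solomon--Tits argument then cancels the contributions of the roots orthogonal to $J$. What remains lies in codimension at least $(s-1)|J|$, where $s$ is the number of archimedean places of $K$. This proves Theorem \ref{thm:A}. When $s=1$ the bound can be attained, and in Section \ref{sec:top} we identify the classes that attain it.

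Several ingredients are borrowed. The use of Franke's filtration in low degrees is due to Li--Sun \cite{LiSun}. Lemma \ref{lem:ST} is the Bruhat filtration argument for continuous functions on flag varieties, as in Monod \cite{Mon}. The part of the cohomology built from invariant forms was studied by Franke \cite{Fra2}. Automorphic methods have also been applied near the top degree by Schwermer \cite{Sch}, Scalamandre \cite{Sca}, and Deng \cite{Deng}, whose subject is the Church--Farb--Putman conjecture for the full group $\SL_n(\Z)$.

\section{A free symplectic Sharbly resolution}\label{sec:free}

In this section we prove Theorem \ref{thm:free}. We use vectors in place of lines, as Lee--Szczarba did, and we express Pal's split terms through a coproduct like that of Ash--Miller--Patzt \cite{AMP}.

For a nonzero vector space $W$, let $\mathrm T(W)$ be the free associative ring on the set $W\setminus0$. Place the generators in degree $1$, and let $\partial$ be the graded derivation sending each generator to $1$. The words that do not span $W$ form a subcomplex. Call the quotient $\tC(W)$, so that $\tC_{\dim W+k}(W)=\Sh_k(W)$. By \cite[Theorem 3.1]{LS}, its homology is $\St(W)$, concentrated in degree $\dim W$.

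Let $W$ be symplectic and let $U$ be a proper nonzero symplectic subspace. Define a map of differential graded rings $\mathrm T(W)\to\mathrm T(U)\otimes\mathrm T(U^\perp)$ by
\[
v\mapsto v\otimes1\quad(v\in U),\qquad v\mapsto1\otimes\mathrm{pr}_{U^\perp}(v)\quad(v\notin U).
\]
If both factors of the image of a word are spanning, then so is the word. Hence we get a chain map $\Delta_U\colon\tC(W)\to\tC(U)\otimes\tC(U^\perp)$. On a given word only finitely many $\Delta_U$ are nonzero, and we put $\Delta=\sum_U\Delta_U$. For $U\subsetneq U'$, a check on ring generators gives $(\Delta_U\otimes1)\Delta_{U'}=(1\otimes\Delta_{U'\cap U^\perp})\Delta_U$. Thus $\Delta$ is coassociative.

Let $\mathrm F(V)=\bigoplus\tC(W_1)\otimes\dots\otimes\tC(W_m)$, graded as in Theorem \ref{thm:free}, and put $\mathrm F(0)=\Z$. On tensors containing $l$ vectors in total, define
\begin{equation}\label{eq:diff}
\mathrm d=\partial+(-1)^l\sum_{j=1}^m(-1)^{j-1}\,1^{\otimes(j-1)}\otimes\Delta\otimes1^{\otimes(m-j)},
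\end{equation}
where $\partial$ is the tensor product differential. Since $\Delta$ is a coassociative chain map, $\mathrm d^2=0$.

\begin{proof}[Proof of Theorem \ref{thm:free}]
The group $\Sp(V)$ permutes the tensors of words, which form a basis. The vectors in such a tensor span $V$, so its stabilizer is trivial. Hence each term is free.

We show by induction on $n$ that the homology of $\mathrm F(V)$ is $\St^\omega(V)$ in degree $0$, with $[a_1,b_1]\otimes\dots\otimes[a_n,b_n]$ representing its apartment class. Filter $\mathrm F(V)$ by $g=\frac12\dim W_1$. After a change of signs, the $g$-th quotient is a shift of $\bigoplus_{\dim W=2g}\tC(W)\otimes\mathrm F(W^\perp)$. By induction and the K\"unneth theorem, its homology is
\[
E_g=\bigoplus_{\dim W=2g}\St(W)\otimes\St^\omega(W^\perp),
\]
in degree $g-1$. The differential $E_g\to E_{g-1}$ sends $[v_1,\dots,v_{2g}]\otimes[y]$ to
\[
\sum_{i<j}(-1)^{i+j-1}[v_1,\dots,\widehat v_i,\dots,\widehat v_j,\dots,v_{2g}]\otimes[\mathrm{pr}\,v_i,\mathrm{pr}\,v_j,y].
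\]
The sum is over pairs for which the remaining vectors span a symplectic subspace, and $\mathrm{pr}$ is the projection to its orthogonal complement. Pal \cite[Propositions 1.7 and 3.7]{Pal} proves that with these maps the sequence $0\to E_n\to\dots\to E_1\to\St^\omega(V)\to0$ is exact, the last map being concatenation of apartments. This completes the induction.
\end{proof}

\section{Differential forms on the Tits building}\label{sec:forms}

In this section we construct a filtered complex that computes $\mc V(G)$, and we bound the cohomology of its graded pieces. From now on coefficients are complex. We allow $S$ to be disconnected or empty.

\subsection{Background}

Write $P_I=L_IN_I$ for the standard Levi decomposition, $Z_I$ for the connected center of $L_I$, and $T=L_\emptyset$. The group $M_I$ is simply connected and is the product of the $M_C$ over the components $C$ of $I$. For a $K$-group $H$, put $H_\infty=H(K\otimes\R)$ and $\mc H^*(H;E)=\varinjlim\tH^*(\Gamma;E)$, the limit being over congruence subgroups of $H(K)$. Let $\mf g$ and $\mf n_I$ be the complexified Lie algebras of $G_\infty$ and $N_{I,\infty}$. Let $\sK\subset G_\infty$ be the standard maximal compact subgroup, with fixed point $o\in X$.

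For a smooth $P(K)$-module $E$, the module $\Ind_P^GE$ consists of the $P(K)$-equivariant functions $G(K)\to E$ that are right invariant under a congruence subgroup. This functor is exact. By strong approximation, smooth $G(K)$-modules are the same as smooth $G(\A_f)$-modules.

\begin{lemma}\label{lem:chev}
Let $I\subset D\subset S$. A subgroup of $P_I(K)$ that contains congruence subgroups of $N_D$, of $P_I\cap M_D$ and of $Z_D$ contains a congruence subgroup of $P_I$.
\end{lemma}
\begin{proof}
The group $P_I$ is an iterated semidirect product of $N_D$, $P_I\cap M_D$ and a subtorus of $T$. So it suffices to find a congruence subgroup of $T$ in our subgroup. Since $(T\cap M_D)\times Z_D\to T$ is an isogeny, our subgroup contains a finite-index subgroup of $T(R)$. By Chevalley \cite{Che}, every such subgroup is a congruence subgroup.
\end{proof}

Put $\mf a_D=X_*(Z_D)\otimes\R$, and embed $A_D=\exp\mf a_D$ in $Z_{D,\infty}$ using $\R\subset K\otimes\R$. The horospherical decomposition of $X$ is
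\[
X=N_{D,\infty}\times X_D\times Y_D\times A_D.
\]
Here $X_D$ is the symmetric space of $M_{D,\infty}$, and $Y_D$ is a Euclidean space of dimension $(s-1)|S\setminus D|$ on which $Z_D(R)$ acts cocompactly by translations. Congruence subgroups of $P_D$ preserve the $A_D$-coordinate. Let $\mc B_D$ be the space of $M_{D,\infty}$-invariant forms on $X_D$, and let $\Lambda_D$ be the space of translation invariant forms on $Y_D$. Both have zero differential.

Let $\rho$ be the half sum of the positive roots. An irreducible finite-dimensional $\mf g$-module $E$ has a highest weight $\xi=(\xi_\sigma)$, indexed by the embeddings $\sigma\colon K\to\CC$. Kostant's theorem \cite[III.3]{BW} says that
\begin{equation}\label{eq:kostant}
\tH^b(\mf n_I;E)=\bigoplus_{\ell(w)=b}E_w.
\end{equation}
Here $w=(w_\sigma)$ runs over tuples of Weyl group elements that are shortest in their cosets $W_Iw_\sigma$, the length is $\ell(w)=\sum\ell(w_\sigma)$, and $E_w$ is the irreducible $L_{I,\infty}$-module with highest weight $(w_\sigma(\xi_\sigma+\rho)-\rho)_\sigma$. We also use the following two theorems.

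\begin{theorem}[Borel--Wallach, {\cite[IV.5 and V.3]{BW}}]\label{thm:BW}
Let $H$ be a connected simple real Lie group with finite center and real rank $m$. Let $\pi$ be an admissible representation of finite length whose matrix coefficients vanish at infinity. Then the relative Lie algebra cohomology of $\pi\otimes E$ vanishes below degree $m$, for every finite-dimensional $E$.
\end{theorem}

By Howe--Moore \cite{HM}, this applies to every nontrivial irreducible unitary $\pi$.

\begin{theorem}[Franke, {\cite[Theorems 14 and 18]{Fra}}]\label{thm:franke}
Let $\mc A_E$ be the space of automorphic forms on $G(K)\backslash G(\A)$ with the generalized infinitesimal character of $E^*$. Its inclusion in the smooth functions gives $\tH^*(\mf g,\sK;\mc A_E\otimes E)\cong\mc H^*(G;E)$. The module $\mc A_E$ has a finite filtration whose associated graded is the direct sum of the square-integrable forms and of direct summands of normalized induced modules
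\[
\Ind_{P_I(\A)}^{G(\A)}\bigl(\pi\otimes e^{\mu}\otimes\operatorname{Sym}\mf a_{I,\CC}^*\bigr),\qquad I\ne S.
\]
Here $\pi$ lies in the discrete spectrum of $L_I(K)A_I\backslash L_I(\A)$, and $\mu\in\mf a^*_{I,\CC}$ has dominant real part.
\end{theorem}

\subsection{A cube of complexes}

For $I,J\subset S$, let $J_I$ be the largest subset $J'\subset J$ with $I\subset(J')^+$. Explicitly, $\alpha\in J$ lies in $J_I$ if and only if every component of $I$ that contains $\alpha$ or is adjacent to $\alpha$ lies in $J$. The set $J_I$ increases with $J$ and decreases with $I$. We note that
\begin{equation}\label{eq:conn}
\text{if $S$ is connected, $I\ne S$ and $I\cup J_I=S$, then $J=S$,}
\end{equation}
because each component of $I$ is then adjacent to a root in $S\setminus I$.

\begin{definition}
Put $D=I\cup J_I$. Let $\Omega_I(J)$ be the complex of smooth forms on $X$ that are
\begin{itemize}
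\item invariant under some congruence subgroup of $P_I$,
\item invariant under $N_{D,\infty}$ and $M_{I\setminus J_I,\infty}$, and
\item annihilated by some power of $\mf a_D$, acting by Lie derivatives.
\end{itemize}
\end{definition}

This is a complex of smooth $P_I(K)$-modules, and it increases with $J$. For $J=S$ only the first condition remains. If $I'\subset I$, then $\Omega_I(J)\subset\Omega_{I'}(J_I)\subset\Omega_{I'}(J)$. Indeed, for $D'=I'\cup J_I$ we have $N_{D'}\subset N_DM_{I\setminus J_I}$, and $\mf a_{D'}$ lies in the span of $\mf a_D$ and the coroots of $I\setminus J_I$. So we can define $\mc T(J)$ to be the total complex of
\[
\Omega_S(J)\to\bigoplus_{|I|=n-1}\Ind_{P_I}^G\Omega_I(J)\to\dots\to\Ind_B^G\Omega_\emptyset(J).
\]
The maps are alternating sums of inclusions, and a $q$-form in the $I$-term has degree $q-|I|$. An element of $\mc T(J)$ is a family of forms indexed by all parabolic $K$-subgroups and equivariant under a congruence subgroup. In particular, the $K$-points of the adjoint group act on $\mc T(J)$. We write $\mc T^D$ for the same construction applied to $M_D$.

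Up to a shift, $\mc T(S)^\Gamma$ is the complex of equivariant augmented cochains on $\TT$ with values in the forms on $X$. Since $\Gamma$ acts properly on $X$, these forms are an injective resolution of $\CC$ over $\CC[\Gamma]$. Hence
\[
\tH^i(\mc T(S))=\varinjlim\operatorname{Ext}^i_\Gamma(\St,\CC),\qquad\tH^0(\mc T(S))=\mc V(G).
\]
The Borel--Serre boundary of $X$ has the homotopy type of $\TT$, compatibly with the action \cite{BS}. So $\mc V(G)=\varinjlim\tH^n_c(\Gamma\backslash X)$, and projection to the term $I=S$ is the natural map $\mc V(G)\to\mc H^n(G;\CC)$, with image $\mc H^n_!(G)$.

Let $\gr_J\mc T$ be the iterated mapping cone of the cube $\{\mc T(J')\}_{J'\subset J}$. This is the total complex of
\[
\mc T(\emptyset)\to\bigoplus_{\alpha\in J}\mc T(\{\alpha\})\to\dots\to\mc T(J),
\]
with $\mc T(J)$ unshifted. Define $\gr_J\Omega_I$ in the same way. Such a complex is acyclic if all maps in one direction of the cube are isomorphisms.

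\begin{lemma}\label{lem:filt}
There are complexes $\mc T(\emptyset)=F_0\subset\dots\subset F_n$ with $F_m/F_{m-1}=\bigoplus_{|J|=m}\gr_J\mc T$, and a quasi-isomorphism $F_n\to\mc T(S)$. The map $\mc T(J)\to\gr_J\mc T$ lifts to $F_{|J|}$, compatibly with the inclusion $\mc T(J)\subset\mc T(S)$.
\end{lemma}
\begin{proof}
The faces of $[0,1]^S$ correspond to pairs $J'\subset J$. Let $F_n$ be the total complex of cellular chains with coefficients $\mc T(J')$ on the face $(J',J)$. The cellular boundary enlarges $J'$ or shrinks $J$. Let $F_m$ be the part with $|J|\le m$. The quotients are as stated, and the vertex $(J,J)$ gives the lift. If we instead filter by $|J'|$, the pieces with $J'\neq S$ are acyclic. So the inclusion of the vertex $(S,S)$ is a quasi-isomorphism. The augmentation $F_n\to\mc T(S)$ is a left inverse to it.
\end{proof}

We next give two smaller models of $\Omega_I(J)$. The weights of $A_I$ on $\bigwedge\mf n_I^*$ have the form $-\lambda$, where $\lambda$ is a nonnegative combination of the roots in $S\setminus I$. Let $\supp\lambda$ be the set of roots that occur, and call $\lambda$ \emph{full} if $\supp\lambda=S\setminus I$. Let $\Theta_{I,\lambda}$ consist of the elements of $(\bigwedge\mf n_I^*)_{-\lambda}\otimes\Omega^*(X_I\times Y_I)$ fixed by a congruence subgroup of $L_I$. We view these as $N_{I,\infty}$-invariant forms on $X$. Put
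\[
\Theta_I(J)=\bigoplus_{\supp\lambda\subset J_I}(\Theta_{I,\lambda})^{M_{I\setminus J_I,\infty}}\subset\Omega_I(J).
\]

\begin{lemma}\label{lem:model}
Let $D=I\cup J_I$.
\begin{enumerate}
\item Pulling back forms from $X_{J_I}\times X_{I\setminus J_I}\times Y_D$ gives an isomorphism
\[
\mc H^*(P_I\cap M_{J_I};\CC)\otimes\mc B_{I\setminus J_I}\otimes\Lambda_D\cong\tH^*(\Omega_I(J)).
\]
In particular, $N_D(K)$ and $Z_D(K)$ act trivially on this cohomology.
\item The inclusion $\Theta_I(J)\subset\Omega_I(J)$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
An $N_{D,\infty}$-invariant form is an element of $\bigwedge\mf n_D^*\otimes\Omega^*(X_D\times Y_D\times A_D)$. Decompose the first factor into $A_D$-weight spaces. In weight $-\lambda$, nilpotence of $\mf a_D$ says that the form depends on $a\in A_D$ as $a^{-\lambda}$ times a polynomial in $\log a$. The other conditions do not involve this coordinate. So $\Omega_I(J)$ is a sum of tensor products $\Xi_\lambda\otimes\Pi_\lambda$, where $\Pi_\lambda$ is the complex of polynomial forms on $\mf a_D$ with differential $d-\lambda\wedge$.

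For $c\ne0$, the operator $\frac{d}{dx}-c$ is invertible on polynomials. Hence $\Pi_\lambda$ is acyclic for $\lambda\neq0$, while $\Pi_0$ resolves $\CC$. Weight zero occurs only in $\bigwedge^0\mf n_D^*$. Therefore $\Omega_I(J)$ is quasi-isomorphic to its subcomplex $\Xi_0$ of forms pulled back from $X_D\times Y_D$.

By Lemma \ref{lem:chev}, $\Xi_0$ is the tensor product of $\mc B_{I\setminus J_I}$ with the forms on $X_{J_I}\times Y_D$ that are invariant under congruence subgroups of $P_I\cap M_{J_I}$ and $Z_D$. The quotients of $Y_D$ are tori, so (1) is the K\"unneth theorem. Now use horospherical coordinates on $X_{J_I}$ for $P_I\cap M_{J_I}$. Then $\Theta_I(J)$ consists of the forms in $\Xi_0$ that are invariant under the unipotent radical and are pulled back along the projection forgetting the split factor. So (2) follows from the Poincar\'e lemma and the fact that invariant forms compute the cohomology of a compact nilmanifold.
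\end{proof}

The next result reduces the study of $\gr_J\mc T$ to two extreme cases.

\begin{prop}\label{prop:product}
Let $J\subset S$, and let $C$ run over its components. There are chain maps, natural in $J'\subset J$,
\[
\mu_{J,J'}\colon\Ind_{P_{J^+}}^G\Bigl(\mc T^{J^\perp}(\emptyset)\otimes\Lambda_{J^+}\otimes\bigotimes_C\mc T^C(J'\cap C)\Bigr)\to\mc T(J'),
\]
with image in the terms $I\subset J^+$. They induce a quasi-isomorphism
\[
\Ind_{P_{J^+}}^G\Bigl(\mc T^{J^\perp}(\emptyset)\otimes\Lambda_{J^+}\otimes\bigotimes_C\gr_C\mc T^C\Bigr)\to\gr_J\mc T.
\]
\end{prop}
\begin{proof}
Parabolic subgroups of $G$ contained in $P_{J^+}$ correspond to tuples of parabolic subgroups of $M_{J^\perp}$ and the $M_C$. Define $\mu_{J,J'}$ by induction in stages and by pulling back products of forms along
\[
X\to X_{J^\perp}\times Y_{J^+}\times\prod_CX_C.
\]
For $I\subset J^+$, the $I$-term of this map is $\Ind_{P_I}^G$ applied to
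\[
\Omega^{J^\perp}_{I\cap J^\perp}(\emptyset)\otimes\Lambda_{J^+}\otimes\bigotimes_C\Omega^C_{I\cap C}(J'\cap C)\to\Omega_I(J').
\]
Here superscripts indicate the ambient group, and Lemma \ref{lem:chev} matches the smoothness conditions. Since $I\subset J^+$, the set $J'_I$ is the union of the sets $(J'\cap C)_{I\cap C}$. By Lemma \ref{lem:model}(1) and the K\"unneth theorem, the displayed map is a quasi-isomorphism.

If $I\not\subset J^+$, then some $\beta\in I\setminus J$ is adjacent to some $\alpha\in J$. For $J'\subset J$, the set $(J'\cup\{\alpha\})_I$ cannot contain $\alpha$, so it equals $J'_I$. Hence $\gr_J\Omega_I$ is acyclic, and these terms contribute nothing.
\end{proof}

\subsection{The empty subdiagram}

\begin{prop}\label{prop:empty}
We have $\tH^i(\mc T(\emptyset))=0$ for $i<0$, and the inclusion of $\Ind_B^G\CC$ induces an isomorphism $\mc E(G)\cong\tH^0(\mc T(\emptyset))$. Moreover, the following sequence is exact:
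\begin{equation}\label{eq:Eres}
0\to\CC\to\bigoplus_{|I|=n-1}\Ind_{P_I}^G\CC\to\dots\to\Ind_B^G\CC\to\mc E(G)\to0.
\end{equation}
\end{prop}

The proof needs a continuous form of the Solomon--Tits theorem.

\begin{lemma}\label{lem:ST}
Let $\mc S$ be a finite set of places, and let all groups stand for their points over $\prod_{v\in\mc S}K_v$. Let $S_0\subset S$ and let $\chi$ be a unitary character of $P_{S_0}$. For $I\subset S_0$, let $\mc I_I$ be the space of continuous functions on $G$ with $f(pg)=\chi(p)f(g)$ for $p\in P_I$. Then
\[
0\to\mc I_{S_0}\to\dots\to\bigoplus_{\alpha\in S_0}\mc I_{\{\alpha\}}\to\mc I_\emptyset
\]
is exact.
\end{lemma}
\begin{proof}
List the elements $w_1,w_2,\dots$ of the product of Weyl groups $W^{\mc S}$ in order of nondecreasing length. Filter each $\mc I_I$ by the subspaces of functions vanishing on $Bw_iB$ for all $i<j$. Let $D_j$ be the set of $\alpha\in S_0$ such that left multiplication by $s_\alpha$ lengthens every coordinate of $w_j$.

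If $I\not\subset D_j$, then $Bw_jB\subset P_Iw_iB$ for some $i<j$, and the $j$-th graded piece of $\mc I_I$ is zero. If $I\subset D_j$, then $B\backslash Bw_jB\to P_I\backslash P_Iw_jB$ is a homeomorphism. Its target is the complement of the closed set $\bigcup_{i<j}P_I\backslash P_Iw_iB$ in the compact set $\bigcup_{i\le j}P_I\backslash P_Iw_iB$. By the Tietze extension theorem, the $j$-th graded piece is then the space of continuous $\chi$-equivariant functions on $Bw_jB$ that vanish at infinity modulo $B$. This space does not depend on $I$.

So the $j$-th graded complex is a fixed vector space tensored with the augmented chain complex of the simplex on $D_j$. It has no homology away from $I=\emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:empty}]
Let $T^1$ be the identity component of the subgroup of $T_\infty$ on which every algebraic character has norm $\pm1$. Let $\Omega'_I\subset\Omega_I(\emptyset)$ consist of the $T^1$-invariant forms. The proof of Lemma \ref{lem:model} shows that both complexes are quasi-isomorphic to their subcomplex $\mc B_I\otimes\Lambda_I$. So we may compute with $\mc F_I=\Ind_{P_I}^G\Omega'_I$.

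\emph{Step 1: an adelic description.} Put $\tau^q=\bigwedge^qT_o^*X\otimes\CC$. By strong approximation, $\mc F_I^q$ is the space of smooth $\sK$-equivariant functions $G(\A)\to\tau^q$ that are left invariant under $P_I(K)$, $N_I(\A)$, $M_I(\A)$ and $T^1$, and on which $\mf a_I$ acts nilpotently from the left.

The fundamental weights $\varpi_\alpha$, $\alpha\notin I$, identify $L_I/M_I$ with $\mathbb G_m^{S\setminus I}$. Using the Iwasawa decomposition $g=bk$, put $x_\alpha(g)=\log|\varpi_\alpha(b)|_\A$. The idele class group modulo the identity component of the archimedean norm one elements is $\R$ times a profinite group. Decomposing under characters of the profinite factors gives
\begin{equation}\label{eq:F}
\mc F_I^q=\bigoplus_{\chi,m}x^m\cdot\bigl(\mc I_I(\chi)\otimes\tau^q\bigr)^{\sK}.
\end{equation}
Here $\chi$ is a finite order character of $T(\A)/T(K)$ and $x^m=\prod x_\alpha^{m_\alpha}$ is a monomial. They are subject to the condition
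\[
I\subset S_0(\chi,m):=\{\alpha:\chi\circ\alpha^\vee=1\text{ and }m_\alpha=0\}.
\]
The space $\mc I_I(\chi)$ consists of the continuous $(P_I(\A),\chi)$-equivariant functions on $G(\A)$ that are fixed by an open subgroup of $G(\A_f)$.

Fix $(\chi,m)$. The functions in $\mc I_I(\chi)$ that are unramified outside a large finite set $\mc S$ form the space $\mc I_I$ of Lemma \ref{lem:ST}, up to imposing invariance under an open subgroup. Invariants under compact groups and increasing unions preserve exactness. So for each $q$, the complex formed by the $\mc F^q_I$ is exact away from $I=\emptyset$. The part with $q=0$ and $m=0$ is \eqref{eq:Eres}. It also follows that $\mc T(\emptyset)$ is quasi-isomorphic to $\mc F_\emptyset/\sum_\alpha\mc F_{\{\alpha\}}$, which lies in nonnegative degrees.

\emph{Step 2: degree zero.} Let $\iota_\beta$ be contraction with the coordinate vector field $\partial/\partial x_\beta$ on the factor $A_\emptyset$ of $X$. This field is $B_\infty$-invariant. Let $\eta\in\Omega'_{\{\alpha\}}$ be a $1$-form. The function $\iota_\beta\eta$ is invariant under $N_{\emptyset,\infty}T^1$. Its value at $a\cdot o$, for $a\in A_\emptyset$, is a fixed multiple of $(a^*\eta)_o(\beta^\vee)$. This is a polynomial in $\log a$ that is constant in the direction $\alpha^\vee$, so $\iota_\beta\eta\in\Omega'_{\{\alpha\}}$. It is zero for $\beta=\alpha$, since $X_{\{\alpha\}}$ has no nonzero invariant $1$-form. As $M_{\{\alpha\}}(K)$ acts trivially on $\Omega'_{\{\alpha\}}$, the map $\eta\mapsto\iota_\beta\eta$ is $P_{\{\alpha\}}(K)$-equivariant. Thus
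\[
\iota_\beta\mc F^1_{\{\alpha\}}\subset\mc F^0_{\{\alpha\}},\qquad\iota_\alpha\mc F^1_{\{\alpha\}}=0.
\]
Multiplication by $x_\beta$ preserves $\mc F^0_{\{\alpha\}}$ for $\beta\ne\alpha$.

Suppose $f\in\mc F^0_\emptyset$ and $df\in\sum\mc F^1_{\{\alpha\}}$. Then $\sum_\beta x_\beta\iota_\beta df\in\sum\mc F^0_{\{\alpha\}}$. The operator $\sum x_\beta\iota_\beta d$ multiplies the $x^m$-summand of \eqref{eq:F} by the degree of $x^m$. Since $\sum\mc F^0_{\{\alpha\}}$ is graded by this degree, it contains all components of $f$ of positive degree. The component of degree zero lies in $\Ind_B^G\CC$ and is closed. The degree zero part of $\sum\mc F^0_{\{\alpha\}}$ is $\sum\Ind^G_{P_{\{\alpha\}}}\CC$. Hence $\tH^0=\mc E(G)$.
\end{proof}

\subsection{A connected diagram}

In this subsection $S$ is connected and nonempty.

\begin{prop}\label{prop:bound}
For every $I\subset S$ we have $\tH^q(\gr_S\Omega_I)=0$ for $q<sn$. Consequently $\tH^i(\gr_S\mc T)=0$ for $i<(s-1)n$.
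\end{prop}

We break the proof into three lemmas. For a Weyl group element $u$, let $\supp u$ be the set of simple roots occurring in a reduced word for $u$. For a tuple $w$ as in \eqref{eq:kostant} and an archimedean place $v$, put $\Sigma_v=\bigcup_{\sigma|v}\supp w_\sigma$. Call a component $C$ of $I$ \emph{active} if $M_{C,\infty}$ acts nontrivially on $E_w$.

\begin{lemma}\label{lem:count}
If $I\neq S$ and $S\setminus I\subset\Sigma_v$ for all archimedean $v$, then $\ell(w)+s\sum_{C\text{ active}}|C|\ge sn$.
\end{lemma}
\begin{proof}
Suppose a component $C$ is not contained in $\Sigma_v$. Follow a path in the diagram from $C\setminus\Sigma_v$ to $S\setminus I$ until it first meets $\Sigma_v$. This gives $\alpha\in C\setminus\Sigma_v$ adjacent to $\supp w_\sigma$ for some $\sigma|v$. For strictly dominant $\zeta$, the difference $\zeta-w_\sigma\zeta$ is a combination of all the roots in $\supp w_\sigma$ with positive coefficients. Taking $\zeta=\xi_\sigma+\rho$ gives
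\[
\langle w_\sigma(\xi_\sigma+\rho)-\rho,\alpha^\vee\rangle>\langle\xi_\sigma,\alpha^\vee\rangle\ge0,
\]
so $C$ is active. Thus $S$ is covered by $\Sigma_v$ and the active components. Now use $|\Sigma_v|\le\sum_{\sigma|v}\ell(w_\sigma)$ and sum over $v$.
\end{proof}

The next lemma is a version of the theorem of Li--Sun \cite{LiSun}; see also Bader--Sauer \cite{BaS}. We include a proof of the form we need.

\begin{lemma}\label{lem:low}
Let $q<sn$. Then $\tH^q(\Omega_S(S)/\mc B_S)=0$, and $\mc H^q(G;E)=0$ for every nontrivial irreducible finite-dimensional $E$.
\end{lemma}
\begin{proof}
The constant functions give the subcomplex $\mc B_S$, and they lie in $\mc A_E$ only for trivial $E$. It suffices to show that the other pieces in Theorem \ref{thm:franke} have no cohomology below degree $sn$.

By strong approximation, a nontrivial representation in the discrete spectrum of $G$ is nontrivial at every place. Theorem \ref{thm:BW} and the K\"unneth theorem give the bound for these.

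Consider an induced piece. By Shapiro's lemma and \eqref{eq:kostant}, its cohomology is built from the relative Lie algebra cohomology of $L_{I,\infty}$ with coefficients in $\pi_\infty\otimes e^{\mu+\rho}\otimes\operatorname{Sym}\mf a_{I,\CC}^*\otimes E_w$, shifted up by $\ell(w)$ \cite[III.3]{BW}. Suppose the term for $w$ is nonzero. Then the Lie algebra of $Z_{I,\infty}$ acts nilpotently on these coefficients. Since $\pi$ is unitary, taking real parts at each archimedean $v$ gives
\[
\sum_{\sigma|v}w_\sigma(\xi_\sigma+\rho)\big|_{\mf a_I}=-[K_v:\R]\operatorname{Re}\mu.
\]
Evaluate on the fundamental coweight of a root $\alpha\notin I$. The right side is at most $0$. If $\alpha\notin\Sigma_v$, these $w_\sigma$ fix the coweight and the left side is positive. Hence $S\setminus I\subset\Sigma_v$.

Let $C$ be active. A nontrivial irreducible finite-dimensional module has no relative Lie algebra cohomology, so $\pi$ is nontrivial on $M_{C,\infty}$. By strong approximation it is nontrivial on every $M_C(K_v)$. By Theorem \ref{thm:BW}, the factor $M_{C,\infty}$ contributes at least $s|C|$ to the degree. Lemma \ref{lem:count} finishes the proof.
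\end{proof}

\begin{lemma}\label{lem:full}
If $I\ne S$ and $\lambda$ is full, then $\mc H^a(L_I;\tH^b(\mf n_I)_{-\lambda})=0$ for $a+b<sn$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:kostant} with $\xi=0$, and suppose a summand $E_w$ of weight $-\lambda$ has $\mc H^a(L_I;E_w)\ne0$. By Lemma \ref{lem:chev}, we may compute using products of congruence subgroups of $Z_I$ and the $M_C$. By Lemma \ref{lem:low}, $a\ge s\sum_{C\text{ active}}|C|$.

Also, a finite-index subgroup of $Z_I(R)$ must act trivially on $E_w$. Fix $\alpha\notin I$, and restrict to a cocharacter of $Z_I$ that is a positive multiple of the fundamental coweight of $\alpha$. A unit $u$ then acts by $\prod_\sigma\sigma(u)^{-m_\sigma}$, where $m_\sigma\ge0$, with strict inequality exactly when $\alpha\in\supp w_\sigma$. Some $m_\sigma$ is positive, as $\lambda$ is full. By Dirichlet's unit theorem, $[K_v:\R]^{-1}\sum_{\sigma|v}m_\sigma$ is independent of $v$. So $\alpha\in\Sigma_v$ for all $v$, and Lemma \ref{lem:count} gives $a+b\ge sn$.
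\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
For $J\neq S$ we have $J_S=\emptyset$, so $\Omega_S(J)=\mc B_S$. Hence $\gr_S\Omega_S$ is quasi-isomorphic to $\Omega_S(S)/\mc B_S$, and Lemma \ref{lem:low} applies.

Let $I\ne S$. By Lemma \ref{lem:model}(2), we may use the cube $J\mapsto\Theta_I(J)$, which splits according to $\lambda$. If $\lambda$ is not full, choose $\alpha\notin I\cup\supp\lambda$. Adding $\alpha$ to $J$ changes $J_I$ at most by adding $\alpha$. This leaves the $\lambda$-summand unchanged, so its iterated cone is acyclic. If $\lambda$ is full, the $\lambda$-summand is zero for $J\ne S$, by \eqref{eq:conn}. So $\gr_S\Omega_I$ is quasi-isomorphic to $\bigoplus_{\lambda\text{ full}}\Theta_{I,\lambda}$. The Hochschild--Serre spectral sequence for $\Theta_{I,\lambda}$ has $\mathrm E_2^{a,b}=\mc H^a(L_I;\tH^b(\mf n_I)_{-\lambda})$, and Lemma \ref{lem:full} applies.

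The last assertion follows because the $I$-term is shifted by $|I|\le n$.
\end{proof}

\section{The top degree cohomology of congruence subgroups}\label{sec:top}

Propositions \ref{prop:product}, \ref{prop:empty} and \ref{prop:bound} together show that, for any $G$ and $J$,
\begin{equation}\label{eq:main}
\tH^i(\gr_J\mc T)=0\qquad\text{for }i<(s-1)|J|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Since $R^\times$ is infinite, $s\ge2$. By \eqref{eq:main} and Lemma \ref{lem:filt}, $F_n/F_0$ has no cohomology in degrees $\le0$. So $\tH^0(\mc T(\emptyset))\to\tH^0(\mc T(S))$ is an isomorphism. By Proposition \ref{prop:empty}, this is the map $\mc E(G)\to\mc V(G)$ that restricts a function on chambers to the top cycles of $\TT$. Taking $\Gamma$-invariants and dualizing gives the complexification of \eqref{eq:LS}.
\end{proof}

\subsection{Rings with finitely many units}

In this subsection and the next, $s=1$. For connected $C$ put $\mc U_C=\tH^0(\gr_C\mc T^C)$. The same three propositions give
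\begin{equation}\label{eq:H0}
\tH^0(\gr_J\mc T)=\Ind_{P_{J^+}}^G\Bigl(\mc E(M_{J^\perp})\otimes\bigotimes_C\mc U_C\Bigr).
\end{equation}
We must identify $\mc U_C$ and show that all these classes lift. When $S$ is connected, Proposition \ref{prop:bound} shows that projection to the term $I=S$ embeds $\mc U_S$ in $\tH^n(\Omega_S(S)/\mc B_S)$.

\begin{lemma}\label{lem:L2}
If $S$ is connected, every class in $\mc U_S$ is represented by a square-integrable harmonic form.
\end{lemma}
\begin{proof}
Represent the class by an $n$-form $\omega$ on $Q=\Gamma\backslash X$, with $\Gamma$ neat and $d\omega\in\mc B_S$. Let $P$ be a maximal parabolic subgroup, which we conjugate to $P_I$. By \eqref{eq:conn}, $\Omega_I(J)\subset\Omega_I(I)$ for all $J\ne S$. So the cocycle condition in $\gr_S\mc T$ gives
\begin{equation}\label{eq:local}
\omega=\omega_P+d\eta_P,\qquad\omega_P\in\Omega_I(I),\quad\eta_P\in\Omega_I(S).
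\end{equation}
By averaging, we may take both forms to be invariant under $\Gamma\cap P$.

Let $j\colon Q\to\widehat Q$ be the reductive Borel--Serre compactification. Let $\mc L_p\subset j_*\Omega^*_Q$ be the sheaf of forms that, together with their differentials, are locally $L^p$ on $\widehat Q$. Zucker \cite[Theorem 3.1.10]{Zuc} proved that for large finite $p$ this complex of fine sheaves resolves $\CC$. Fix such a $p\geq2$. For open $U\subset\widehat Q$, the $n$-th cohomology of the sections of $j_*\Omega^*_Q/\mc L_p$ over $U$ is then $\tH^{n+1}(U,U\cap Q)$. Since $d\omega$ is bounded, $\omega$ defines a class $z\in\tH^{n+1}(\widehat Q,Q)$. We claim that $z=0$.

Let $Q_1\subset\widehat Q$ be the open set consisting of $Q$ and the strata of the maximal parabolic subgroups. The forms $\omega_P$ and $d\omega_P$ are $N_{I,\infty}$-invariant and $\mf a_I$-nilpotent. So their norms grow at most polynomially in $\log a$, locally uniformly on $X_I$. The volume density decays exponentially in $\log a$. Hence $\omega_P$ is a section of $\mc L_p$ near each point of the stratum of $P$. By \eqref{eq:local}, $z$ restricts to zero in $\tH^{n+1}(Q_1,Q)$. It remains to show that $\tH^{n+1}(\widehat Q,Q_1)=0$.

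This is a local calculation of the kind made in \cite{GHM}. Let $i$ be the inclusion of a stratum of type $I$, with $k=|S\setminus I|\geq2$. A normal slice to it is a quotient of the product of a nilmanifold for $N_I$ with $(0,\infty]^{S\setminus I}$. Over the face on which exactly the coordinates in $D\setminus I$ are finite, the nilmanifold is collapsed to one for $N_I/N_D$. The stalk of $i^!\CC$ is the compactly supported cohomology of the slice. Filtering by faces gives a spectral sequence with
\[
\mathrm E_1=\bigoplus_{I\subset D\subset S}\tH^{*-|D\setminus I|}(\mf n_I/\mf n_D),
\]
whose first differential is the alternating sum of the inflation maps. Now $\tH^*(\mf n_I/\mf n_D)$ is the sum of the $\tH^*(\mf n_I)_{-\lambda}$ with $\supp\lambda\subset D$. So only full weights survive, and the cohomology sheaves of $i^!\CC$ are the local systems $\bigoplus_{\lambda\text{ full}}\tH^{*-k}(\mf n_I)_{-\lambda}$. By Lemma \ref{lem:full}, $i^!\CC$ has no hypercohomology below degree $n+k\ge n+2$. Filtering $\widehat Q\setminus Q_1$ by strata proves the claim.

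After changing $\omega$ by an exact form, we may therefore assume it is $L^p$, and hence $L^2$. The invariant form $b=d\omega$ is coclosed and $L^2$. Since $Q$ is complete, $\langle b,b\rangle=\langle\omega,d^*b\rangle=0$. So $\omega$ is a closed $L^2$ form. By the Kodaira decomposition it is cohomologous to a harmonic $L^2$ form.
\end{proof}

By Borel--Garland \cite{BG}, the harmonic $L^2$ forms of degree $n$ and all levels make up the module
\begin{equation}\label{eq:disc}
\bigoplus_\pi\tH^n(\mf g,\sK;\pi_\infty)\otimes\pi_f,
\end{equation}
where $\pi$ runs over the discrete spectrum, with multiplicity. The trivial representation contributes the invariant forms. So $\mc U_S$ is a sum of modules $\pi_f$ with $\pi$ nontrivial.

\begin{lemma}\label{lem:onto}
If $S$ is connected, then $\mc V(G)\to\mc U_S$ is onto.
\end{lemma}
\begin{proof}
The cokernel embeds in $\tH^1(F_{n-1})$. If it is nonzero, then for some nontrivial $\pi$ the module $\pi_f$ is a subquotient of $\Ind_{P_I}^G\tH^*(\Omega_I(J))$ for some $I$ and some $J\ne S$. For $I=S$ this is the trivial module $\mc B_S$. So $I\ne S$, and $D=I\cup J_I\neq S$ by \eqref{eq:conn}.

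By Lemma \ref{lem:model}(1) and induction in stages, $\pi_f$ is a subquotient of the unnormalized parabolic induction of a smooth $L_D(\A_f)$-module on which $Z_D(K)$ acts trivially. The closure of $Z_D(K)$ is cocompact in $Z_D(\A_f)$. So $Z_D(\A_f)$ acts on this module through finite order characters.

Take a finite place $v$ at which $\pi$ is unramified, and let $\theta$ be the real part of the exponent of its Satake parameter. On an induced module, the spherical Hecke algebra of $G(K_v)$ acts through its finite map to that of $L_D(K_v)$. It follows that some Weyl conjugate of $\theta$ agrees with $-\rho$ on $\mf a_D$. Thus $\theta$ is not in the interior of the convex hull of the Weyl orbit of $\rho$. On the other hand, $\pi_v$ is unitary and nontrivial, so its matrix coefficients vanish at infinity \cite{HM}. This forces $\theta$ to lie in that interior \cite[XI.3]{BW}, a contradiction.
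\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:B}]
By \eqref{eq:main}, the groups $\tH^0(F_m)$ form a filtration of $\mc V(G)$ whose $m$-th quotient embeds in $\bigoplus_{|J|=m}\tH^0(\gr_J\mc T)$. Apply Lemma \ref{lem:onto} to each component of $J$. It shows that the classes in the image of $\mu_{J,J}$ map onto \eqref{eq:H0}. By Lemma \ref{lem:filt}, the embeddings are therefore isomorphisms.

It remains to show that $\mc U_S\cong\mc H^n_!(G)$ for connected $S$. The surjection $\mc V(G)\to\mc U_S$ factors through $\mc V(G)\to\mc H^n_!(G)$, since both maps project to the term $I=S$. Its kernel is $\tH^0(F_{n-1})$, which we have just seen is spanned by the images of the $\mu_{J,J}$ with $J\ne S$. These classes have representatives with no term $I=S$. For $J\ne\emptyset$ this is because $J^+\ne S$, and for $J=\emptyset$ it follows from Proposition \ref{prop:empty}. So they vanish in $\mc H^n_!(G)$, and the two surjections have the same kernel.
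\end{proof}

\subsection{Interior cohomology in types A and C}

The second assertion of Theorem \ref{thm:B} follows from the next proposition, applied to the groups $M_C$.

\begin{prop}
Let $G$ be $\SL_{n+1}$ or $\Sp_{2n}$. Then $\mc H^n_!(G)=0$ if $K=\Q$ and $n\ge3$, or if $K$ is imaginary quadratic and $n\ge2$.
\end{prop}
\begin{proof}
Interior classes have harmonic $L^2$ representatives. Since $\mc H_!^n(G)\cong\mc U_S$ has no trivial constituent, only nontrivial $\pi$ in \eqref{eq:disc} are needed.

\textbf{Case 1: $G=\SL_{n+1}$.} At deep level, our locally symmetric spaces are the components of those of $\GL_{n+1}$. So we may use the representations $\pi$ in the discrete spectrum of $\GL_{n+1}$ that are not characters. By strong multiplicity one we may treat them one at a time.

By M\oe glin--Waldspurger \cite{MW}, there are a factorization $n+1=dm$ with $d\ge2$ and a unitary cuspidal representation $\tau$ of $\GL_d$ such that the constant term embeds $\pi$ in the normalized induced representation
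\[
\mc I=\tau|\det|^{(1-m)/2}\times\tau|\det|^{(3-m)/2}\times\dots\times\tau|\det|^{(m-1)/2}.
\]
If $\pi_\infty$ has cohomology, then a twist of $\tau$ is algebraic, so $\tau_\infty$ is tempered by Clozel's purity lemma \cite[Lemme 4.9]{Clo}.

If $m=1$, then $\pi_\infty$ is tempered. Its cohomology starts in degree $\lfloor(n+1)^2/4\rfloor$ in the real case and $n(n+1)/2$ in the complex case \cite[III.5]{BW}. Under our hypotheses this exceeds $n$.

Suppose $m\ge2$, and arrange the $n+1$ real exponents of $\mc I$ in decreasing order. Their partial sum at position $jd$ is $dj(m-j)/2$, while that of $\rho$ is $d^2j(m-j)/2$. By concavity, every proper partial sum is strictly smaller than that of $\rho$. So the matrix coefficients of all constituents of $\mc I_\infty$ vanish at infinity on $G_\infty$ \cite[IV.4--5]{BW}. By Theorem \ref{thm:BW}, neither $\mc I$ nor $\mc I/\pi$ has cohomology below degree $n$. In particular, $\tH^n(\mf g,\sK;\pi)$ injects into $\tH^n(\mf g,\sK;\mc I)$.

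Let $P_I$ be the inducing parabolic subgroup. By \cite[III.3]{BW}, the cohomology of $\mc I$ has the form $H'\otimes\bigwedge\mf a_{I,\CC}^*$, where $H'$ is induced from cuspidal cohomology of $L_I$ with coefficients in $\tH^*(\mf n_I)$. Since cuspidal cohomology injects into cohomology, $H'$ injects into the cohomology of the Borel--Serre faces of type $I$. There is no cohomology below degree $n$, so the degree $n$ part lies in $H'\otimes\bigwedge^0$. The restriction of a closed form to a face is cohomologous to its constant term. Thus every nonzero degree $n$ class of $\pi$ is nonzero on the boundary, and is not interior.

\textbf{Case 2: $G=\Sp_{2n}$ and $K$ is imaginary quadratic.} A nontrivial irreducible unitary representation of $\Sp_{2n}(\CC)$ has no cohomology below degree $2n-1$ \cite[Section 8]{VZ}, and $2n-1>n$.

\textbf{Case 3: $G=\Sp_{2n}$ and $K=\Q$.} By Vogan--Zuckerman \cite{VZ}, a nontrivial unitary representation with cohomology is attached to a nonzero $x\in\R^n$. Its cohomology starts in degree $\#\{i\le j:x_i+x_j\neq0\}$. If $x$ has $k$ nonzero entries, this is at least $kn-\binom k2-\lfloor k^2/4\rfloor$, which exceeds $n$ when $k\ge2$ and $n\ge3$. For $k=1$, the harmonic $n$-forms are holomorphic or antiholomorphic. The holomorphic ones are Siegel modular forms of weight $(n+1,1,\dots,1)$.

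So an interior class is $[\omega_1]+[\overline{\omega_2}]$, with $\omega_1,\omega_2$ holomorphic of this weight. Take a neat level and a smooth projective toroidal compactification with normal crossing boundary $\mathsf D$. Holomorphic forms below the top degree extend across $\mathsf D$ \cite{FP}. Hence $[\omega_1]$ and $[\overline{\omega_2}]$ are the Hodge components of our class, and both $[\omega_i]$ are interior.

By strictness of the Hodge filtration \cite{Del}, $[\omega_i]$ comes from $F^n\tH^n_c$, that is, from a section of $\Omega^n(\log\mathsf D)(-\mathsf D)$. Global logarithmic forms inject into cohomology, so $\omega_i$ is that section. Thus $\omega_i$ is a cusp form. But a Siegel modular form whose weight has last entry less than $n/2$ is singular: its Fourier coefficients at positive definite matrices vanish \cite{Wei,Fre}. Since $1<n/2$, we get $\omega_i=0$.
\end{proof}

\subsection{The dimension formulas}

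\begin{proof}[Proof of Corollary \ref{cor:A}]
Let $U$ be the closure of $\Gamma(\mf b)$ in $G(\A_f)$. Then $P_I(K)\backslash G(K)/\Gamma(\mf b)=P_I(K)\backslash G(\A_f)/U$. This set maps onto
\[
P_I(\A_f)\backslash G(\A_f)/U=P_I(R/\mf b)\backslash G(R/\mf b).
\]
By strong approximation for $M_IN_I$, each fiber is a product of $n-|I|$ copies of the ray class group of modulus $\mf b$, which has order $t$. So there are $o_I$ double cosets, for any number ring $R$. The formula now follows from Theorem \ref{thm:A} by taking $\Gamma(\mf b)$-invariants in \eqref{eq:Eres}.

For $\mf b=R$ we have $o_I=h^{n-|I|}$, which gives (1). For prime $\mf b$, the Bruhat decomposition turns the formula into
\[
\sum_{w\in W}|\F|^{\ell(w)}\,t^{d(w)}(t-1)^{n-d(w)},
\]
where $W$ is the Weyl group and $d(w)$ is the number of descents of $w$. If $t=1$, only the longest element contributes, and we get the dimension of the Steinberg module of $G(\F)$. If $t>1$, the sum is larger. Reduction modulo $\mf b$ maps $\St_{\Gamma(\mf b)}$ onto that Steinberg module, because $G(R)\to G(\F)$ is onto and so apartments lift. This gives (2).
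\end{proof}

\begin{remark}
For prime $\mf b$ and infinite $R^\times$, the same description shows that the Steinberg representation of $G(\F)$ occurs $h^n$ times in the top cohomology. When $h>1$ this disagrees with the multiplicity one statement in the preprint \cite{Sca}. The disagreement can be seen without our methods. For $\SL_2$, the cusps of $\Gamma(\mf b)$ map equivariantly onto $\mathbb P^1(\F)\times\mathrm{Cl}(R)$, which already gives $h$ copies.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Apply \eqref{eq:Eres} to $M_{J^\perp}$. This resolves the $J$-summand of Theorem \ref{thm:B} by the modules $\Ind_{P_{I\cup J}}^G\bigotimes_C\mc H_!^{|C|}(M_C)$ with $I\subset J^\perp$. We have $G(\Q)=P_{I\cup J}(\Q)G(\Z)$, and $\Gamma(N)$ is normal in $G(\Z)$. So each of the $o_{I\cup J}$ double cosets has a representative with stabilizer $\Gamma(N)\cap P_{I\cup J}$. Since $-1\not\equiv1\pmod N$, the Levi image of this group is the level $N$ subgroup of $M_{I\cup J}(\Z)$. The $\Gamma(N)$-invariants of the induced module therefore have dimension $c_J\,o_{I\cup J}$. Taking the alternating sum over $I$ and summing over $J$ gives the formula.
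\end{proof}

\end{document}
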